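\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}
\newtheorem{ex}{Example}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Cc}{\mathcal C}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\CR}{\operatorname{CR}}
\newcommand{\CLE}{\mathrm{CLE}}

\begin{document}
\title[Minkowski content of CLE carpets]{Minkowski content of CLE carpets
and the volume of critical Ising clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every $\kappa\in(8/3,4]$, the carpet of the conformal loop
ensemble $\CLE_\kappa$ almost surely has a non-trivial Minkowski content, and
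that the defining limit converges in $L_1$ at a power rate. The proof rests on
a planar version of the method of Kartashov and Kulik, which compares additive
functionals through their characteristics. The same estimate shows that the
normalized volumes of the spin clusters of the critical Ising model converge to
the Minkowski contents of $\CLE_3$ carpets.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Upsilon$ be a random closed set in the plane, of fractional dimension.
One can try to measure its volume by the area of its $r$-neighbourhood,
multiplied by a power of $r$. If $\Upsilon$ is the scaling limit of a lattice
cluster, one can also count the sites of that cluster. We ask whether these
quantities converge, and whether the limits agree, when $\Upsilon$ has a
spatial Markov property. Our starting point is the analogous question for
functionals that are additive in time. Extending a theorem of Dynkin
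\cite{Dy}, Kartashov and Kulik \cite{KK} showed that additive functionals of
Markov chains converge as soon as their \emph{characteristics}, that is, their
conditional means, converge uniformly. They realize the two functionals on one
process, which is Markov at the points of a coarse partition of time, and
estimate the second moment of the difference block by block.

The sets considered here come from the conformal loop ensembles
$\CLE_\kappa$, $8/3<\kappa<8$, of \cite{Sh,SW}. The set of points surrounded
by no loop is called the carpet if $\kappa\le4$ and the gasket if $\kappa>4$.
Its dimension is $2-\alpha$, where
\begin{equation}\label{alpha}
\alpha=\frac{(8-\kappa)(3\kappa-8)}{32\kappa};
\end{equation}
for carpets see \cite{SSW,NW}. Miller and Schoug \cite{MS} constructed a
canonical conformally covariant measure on this set. Their construction passes
through Liouville quantum gravity and leaves open whether the measure is the
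Minkowski content, and even whether that content exists. Miller and Yuan
\cite{MY} recently identified the two for the gasket, $4<\kappa<8$. To our
knowledge, the case of the carpet has remained open.

We settle it for all $\kappa\in(8/3,4]$, the critical value $4$ included.
Theorem \ref{tCLE} states that the measures
$$
r^{-\alpha}\one\{\dist(z,\Upsilon)\le r\}\,dz
$$
converge almost surely as $r\to0$, with a power rate in $L_1$, to a
conformally covariant measure whose support is the whole carpet. We then show
that, for $\kappa=3$, this content is the scaling limit of the number of sites
in the spin clusters of the critical Ising model (Theorems \ref{tIsing} and
\ref{tAll}).

The method is that of \cite{KK}, with the partition of time replaced by a
square grid. Once the loops that meet the grid are known, the cells are
independent. Hence two approximations of the volume are close if their
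conditional means are close, and only one-point functions have to be computed.
In contrast with \cite{KK}, the characteristics do not converge uniformly:
there is no control near the revealed loops. We therefore discard an
exceptional set, and prove that it carries little mass by means of a
correlation inequality.

Let us indicate the other sources of the argument. The Minkowski content of
SLE was constructed by Lawler and Rezaei \cite{LR}, and our one-point estimate
combines their use of distortion bounds with the diffusion of \cite{SSW}.
Loop soups without the loops that surround a point occur in the work of Qian
\cite{Qi}. The coupling through circuits in Section 5 follows Kesten
\cite{Ke} and Garban, Pete and Schramm \cite{GPS}. Scaling limits of cluster
measures were obtained in \cite{GPS} for percolation and in \cite{CCK} for the
FK-Ising model. Connection probabilities of spin clusters and their relation
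to the measure of \cite{MS} are studied in \cite{CLWZ}. In view of these
papers, the main point of Theorems \ref{tIsing} and \ref{tAll} is that the
limit is the Minkowski content. Related recent results concern the length of
FK interfaces \cite{OA} and the reconstruction of the Ising magnetization from
its loops \cite{CGS}.

Section 2 introduces Markov splittings and gives the two examples that we
need. Section 3 contains the general estimate. It is applied to the carpet in
Section 4, to the boundary cluster of the Ising model in Section 5, and to all
clusters together in Section 6. The letters $c,C,\eta,\theta$ denote positive
constants that may change from line to line.

\section{Markov splitting}

Let $D$ be a bounded open subset of the plane and $d(z)=\dist(z,\partial D)$.
We write $B(z,r)$ for the open disc and $\DD=B(0,1)$. For $\eps\in(0,1/2)$, let
$\Lambda_\eps$ be the union of the horizontal and vertical lines through the
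points of $\eps\ZZ^2$. The components of its complement are called
\emph{cells}. Put
$$
D_\eps=\{z\in D:\dist(z,\Lambda_\eps\cup\partial D)\ge\eps^2\}.
$$

\begin{dfn}
Let $m_1,m_2$ be non-negative measurable random fields on $D$. An
\emph{$\eps$-splitting} of $(m_1,m_2)$ is a $\sigma$-field $\Fc$ together with
an $\Fc$-measurable random set $G\subset D_\eps$, with the following property.
Given $\Fc$, the restrictions of $(m_1,m_2)$ to the sets $G\cap Q$ are
independent for different cells $Q$. The \emph{characteristics} of the fields
are $f_i(z)=E[m_i(z)|\Fc]$.
\end{dfn}

\begin{ex}\label{eCLE}
Let $D$ be simply connected and $\kappa\in(8/3,4]$. We use the following
results of Sheffield and Werner \cite{SW}. Take a Brownian loop soup in $D$
with the intensity that corresponds to $\kappa$. Two of its loops are in the
same cluster if a finite chain of intersecting loops joins them. The outer
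boundaries of the outermost clusters form a $\CLE_\kappa$. These are disjoint
simple loops in $D$, their law is conformally invariant, and each fixed point
is a.s.\ surrounded by one of them. In $\DD$, only finitely many of them have
diameter larger than a given positive number.

The ensemble has the \emph{restriction property}. For a simply connected
$U\subset D$, obtain $U^*$ from $U$ by removing the closure of the union of
the filled loops that are not contained in $U$. Given those loops, the
components of $U^*$ carry independent copies of $\CLE_\kappa$. The
\emph{carpet} $\Upsilon$ is $\overline D$ with the interiors of all loops
removed.

Let $\Fc$ be generated by the $\CLE$ loops that meet $\Lambda_\eps$. Let $W$
be the union of the sets $U^*$ over the components $U$ of
$D\setminus\Lambda_\eps$. Each $U$ is simply connected, and each $U^*$ is
$\Fc$-measurable. By the restriction property, the law of the loops inside
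$U$, given all the other loops, depends on $\Fc$ alone. Hence, given $\Fc$,
the components of $W$ carry independent copies of $\CLE_\kappa$. Put
\begin{equation}\label{G}
\rho=\eps^3,\qquad G=\{z\in D_\eps: B(z,\rho)\subset W\}.
\end{equation}
Then $(\Fc,G)$ is an $\eps$-splitting of any pair of fields whose values at
$z$ are determined by $\Upsilon\cap B(z,\rho)$.
\end{ex}

\begin{ex}\label{eIsing}
For a finite set $V\subset\ZZ^2$ with connected complement, let $P_V$ be the
critical Ising measure with all spins outside $V$ equal to $+$. Paths and
circuits are nearest-neighbour ones. Two sites are $*$-adjacent if they are
corners of one face. Let $\Cc$ be the set of sites joined to $V^c$ by a path
of $+$ spins; in particular $V^c\subset\Cc$. The $*$-connected components of
$\ZZ^2\setminus\Cc$ are called \emph{holes}.

Rescale the lattice by $\delta$, and let $\eps$ be a multiple of $\delta$. Let
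$H$ be the union of the holes that meet $\Lambda_\eps$, and let $\partial H$
be the set of sites outside $H$ that are $*$-adjacent to $H$. Put
$$
S=(\Lambda_\eps\cup\partial H\cup V^c)\setminus H,\qquad W=V\setminus(H\cup S).
$$
All sites of $S$ belong to $\Cc$. The set $S$ is connected: the outer
$*$-boundary of a hole is connected (see \cite{Ti}), so one can follow the
grid and walk around each hole on the way. The sites of $H$ adjacent to $S$
have spin $-$. Consequently, a change of spins in $W$ leaves $S$ inside $\Cc$
and does not change $H$. All neighbours of $W$ lie in $W\cup S$.

It follows that, given $\Fc=\sigma(H)$, the spins in $W$ have law $P_W$, and
$\Cc\cap W$ is the same whether it is defined for $V$ or for $W$. Under $P_W$,
different cells are independent. We extend functions of a site as constants to
the square of side $\delta$ centred at that site, and take for $D$ the
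interior of the union of the squares centred in $V$. Define $G$ by (\ref{G}),
where the inclusion now refers to the sites within distance $\rho$ of the site
of $z$. For $\delta$ small compared with $\rho$, this is an $\eps$-splitting
of any pair of fields determined by $\Cc$ within distance $\rho$.
\end{ex}

\section{Main estimate}

\begin{thm}\label{tMain}
Let $0<a\le1/4$ and $\beta>a$, and let $K\subset D$ be a Borel set with
$J=\int_Kd(z)^{-\beta}dz<\infty$. Let $(\Fc,G)$ be an $\eps$-splitting of
$(m_1,m_2)$. Suppose that, for some $A,\Delta>0$ and for $i=1,2$, the
following conditions hold.
\begin{enumerate}
\item For $z,w\in D$,
$$
Em_i(z)\le A\,d(z)^{-a},\qquad
Em_i(z)m_i(w)\le A\big(|z-w|\wedge d(z)\wedge d(w)\big)^{-2a}.
$$
\item For $z\in D_\eps$, \ $E[m_i(z);\,z\notin G]\le\Delta\,d(z)^{-a}$.
\item For $z\in D_\eps$, \ $E[|f_1(z)-f_2(z)|;\,z\in G]\le\Delta\,d(z)^{-a}$.
\end{enumerate}
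Then, for every Borel function $\varphi$ with $|\varphi|\le\one_K$,
$$
E\Big|\int\varphi\,(m_1-m_2)\,dz\Big|\le C(\eps^\theta+\Delta),
$$
where $C$ and $\theta$ depend only on $a$, $\beta$, $A$, and upper bounds for
$J$ and $\diam D$.
\end{thm}

\begin{rem}
Condition 3 corresponds to the convergence of characteristics in \cite{KK}.
Condition 1 makes single blocks negligible. Condition 2 is the price for
having Condition 3 on $G$ only. The two-point bound need not be sharp, and in
both applications it comes from monotonicity.
\end{rem}

\begin{proof}
Put $Y_Q=\int_{G\cap Q}\varphi(m_1-m_2)\,dz$ and $Y=\sum_QY_Q$.

\begin{lem}\label{lVar}
$E(Y-E[Y|\Fc])^2\le C\eps$.
\end{lem}

\begin{proof}
The off-diagonal terms vanish by conditional independence. So the left-hand
side is at most
$$
\sum_QEY_Q^2\le2\sum_{i=1}^2\sum_Q\iint_{(D_\eps\cap Q)^2}Em_i(z)m_i(w)\,dz\,dw.
$$
On $D_\eps$ we have $d\ge\eps^2$. By Condition 1 the last expression is at most
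$$
4A|D|\int_{|v|\le2\eps}\big(|v|^{-2a}+\eps^{-4a}\big)\,dv\le C\eps^{2-4a}\le C\eps.
\qedhere
$$
\end{proof}

H\"older's inequality gives
$\int_Nd^{-a}dz\le J^{a/\beta}|N|^{1-a/\beta}$ for every $N\subset K$. With
$N=K$, Conditions 3 and 2 yield
$$
E\big|E[Y|\Fc]\big|\le C\Delta,\qquad
E\int_{(K\cap D_\eps)\setminus G}(m_1+m_2)\,dz\le C\Delta.
$$
The set $K\setminus D_\eps$ has area at most $C\eps+J\eps^{2\beta}$. By
Condition 1 and the same inequality, the expected integral of $m_1+m_2$ over
it is at most $C\eps^\theta$. These three bounds and Lemma \ref{lVar} give the
assertion.
\end{proof}

\section{The Minkowski content of the carpet}

Let $\kappa\in(8/3,4]$, so that $0<\alpha\le1/8$ in (\ref{alpha}). Let
$\Upsilon$ be the $\CLE_\kappa$ carpet in a bounded simply connected domain
$D$. Denote the conformal radius of $D$ seen from $z$ by $\CR(z,D)$, and put
$$
E_r(z)=\{\dist(z,\Upsilon)\le r\},\qquad
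\mu_r(dz)=r^{-\alpha}\one_{E_r(z)}\,dz,\quad z\in D.
$$

\begin{thm}\label{tCLE}
There are a constant $c_\kappa\in(0,\infty)$ and a random Radon measure $\mu$
on $D$ with the following properties.
\begin{enumerate}
\item Almost surely $\mu_r\to\mu$ vaguely in $D$ as $r\to0$. For every
$\varphi\in C_c(D)$ and all small $r$,
$E|\mu_r(\varphi)-\mu(\varphi)|\le C_\varphi r^\theta$.
\item $E\mu(dz)=c_\kappa\CR(z,D)^{-\alpha}dz$, and the support of $\mu$ is
a.s.\ $\Upsilon\cap D$. If $f$ maps $D$ conformally onto a bounded domain,
then the measure of the image carpet is a.s.\ the push-forward of
$|f'|^{2-\alpha}\mu$.
\item If $\partial D$ has upper Minkowski dimension less than $2-\alpha$,
then, a.s.\ and in $L_1$,
$$
r^{-\alpha}\operatorname{Area}\{z\in\mathbb C:\dist(z,\Upsilon)\le r\}
\longrightarrow\mu(D)\in(0,\infty).
$$
\end{enumerate}
\end{thm}

\begin{rem}
The measure $\mu$ is a local function of $\Upsilon$. On each component of a
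set $U^*$ it is therefore the content of the $\CLE_\kappa$ carried by that
component. This Markov property, conformal covariance and a locally finite
mean characterize the measure of \cite{MS} up to a constant factor. Thus that
measure is a multiple of the Minkowski content. No result of \cite{MS} or
\cite{MY} is used below.
\end{rem}

\begin{proof}
We begin with the one-point function.

\begin{lem}\label{lOne}
Let $R=\CR(z,D)$. Uniformly in $D$ and $z$, we have
$P(E_r(z))\le C(r/R)^\alpha$ for all $r>0$, and
$$
P(E_r(z))=c_\kappa(r/R)^\alpha\big(1+O((r/R)^\eta)\big),\qquad r/R\to0.
$$
\end{lem}

\begin{proof}
Take first $D=\DD$ and $z=0$. We use the radial
$\mathrm{SLE}_\kappa(\kappa-6)$ description of the loop around the origin
\cite{Sh,SSW,SW}. There is a radial Loewner chain $(\Omega_t)_{t\le T}$ with
$\CR(0,\Omega_t)=e^{-t}$ such that $\Omega_T$ is the interior of this loop.
The angle $\vartheta_t$ between the driving point and the force point is a
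diffusion with generator
$$
\frac\kappa2\,\partial^2+\frac{\kappa-4}2\cot(\vartheta/2)\,\partial .
$$
It starts at $0$, is instantaneously reflected there, and $T$ is its hitting
time of $2\pi$. Let $g_s:\Omega_s\to\DD$ be the Loewner map. Given the chain
up to a time $s<T$, the law of $g_s(\Omega_T)$ depends, up to rotation and
reflection, only on $\vartheta_s$. By \cite[Theorem 1]{SSW}, $Ee^{\lambda T}$
is finite exactly for $\lambda<\alpha$.

The scale density of $\vartheta$ is $\sin^{8/\kappa-2}(\vartheta/2)$, and the
speed density is proportional to its reciprocal. Both are integrable, so both
endpoints are regular. The killed process therefore has a discrete spectrum
and an eigenfunction expansion \cite[\S4.11]{IM}. The lowest eigenvalue is
simple, its eigenfunction is positive on $[0,2\pi)$, and by the above this
eigenvalue is $\alpha$. Hence, for a non-zero finite measure $\nu$ and some
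$\eta\le1$,
\begin{equation}\label{qsd}
\big\|e^{\alpha s}P(\vartheta_s\in\cdot\,,\,T>s)-\nu\big\|_{TV}\le Ce^{-\eta s}.
\end{equation}

For a domain $\Omega\ni0$ put $\iota(\Omega)=\dist(0,\partial\Omega)$. Let
$p(r)=P(\iota(\Omega_T)\le r)$ and $F(r)=r^{-\alpha}p(r)$. By (\ref{qsd}) and
the Koebe $1/4$ theorem, $F$ is bounded away from $0$ and $\infty$ on $(0,1]$.
If $f$ is conformal on $\DD$ and $f(0)=0$, then the growth theorem gives, for
$\Omega\subset\DD$ with $\iota=\iota(\Omega)<1$,
\begin{equation}\label{koebe}
|f'(0)|\frac{\iota}{(1+\iota)^2}\le\iota(f(\Omega))\le|f'(0)|\frac{\iota}{(1-\iota)^2}.
\end{equation}
Apply this to $f=g_s^{-1}$. For $u\le1/4$ we obtain
$$
p\Big(\frac{e^{-s}u}{(1+u)^2}\Big)\le P\big(T>s,\ \iota(g_s(\Omega_T))\le u\big)
\le p\Big(\frac{e^{-s}u}{(1-u)^2}\Big).
$$
(The event on the left forces $T>s$, again by the $1/4$ theorem.) By the
Markov property and (\ref{qsd}), the middle term equals
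$e^{-\alpha s}(N(u)+O(e^{-\eta s}))$, where $N(u)$ does not depend on $s$.
For $r\le u^2$, choose $s$ so that the argument on the left, and then the one
on the right, equals $r$. This gives
$$
(1-u)^{2\alpha}\,\frac{N(u)-C(r/u)^\eta}{u^\alpha}\le F(r)\le
(1+u)^{2\alpha}\,\frac{N(u)+C(r/u)^\eta}{u^\alpha}.
$$
Since $F$ is bounded, it follows that
$$
|F(r)-F(r')|\le Cu+Cu^{-\alpha-\eta}r^\eta,\qquad r'\le r\le u^2 .
$$
Take $u=r^{\eta/(1+\alpha+\eta)}$. Then $F(r)$ converges at a power rate to a
limit $c_\kappa>0$. The case of general $D$ follows from conformal invariance
and (\ref{koebe}).
\end{proof}

The next lemma says that large loops stay away from a typical point of the
carpet. It will control the exceptional set.

\begin{lem}\label{lBig}
For $z\in D$ and $0<r\le\rho<u$, the probability that $E_r(z)$ occurs and some
$\CLE$ loop meets both $B(z,\rho)$ and $B(z,u)^c$ is at most
$C(\rho/u)^\eta P(E_r(z))$.
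\end{lem}

\begin{proof}
Let $z=0$. Say that a set \emph{encloses radius $t$} if $\overline{B(0,t)}$
lies in the interior of the filling of its closure. For any configuration of
loops, let $\mathcal E$ be the event that no cluster encloses radius $r$. Let
$\mathcal H$ be the event that some cluster meets $B(0,2\rho)$ and
$B(0,u/2)^c$. The first event is decreasing and the second is increasing. For
the soup $\omega$, the event $\mathcal E$ is $E_r(0)$. Each $\CLE$ loop lies
in the closure of a cluster, so it suffices to bound
$P(\omega\in\mathcal E\cap\mathcal H)$.

Split $\omega$ into the loops $\omega^\times$ that enclose radius $\rho$ and
the remaining loops $\omega^\circ$. These parts are independent, and
$\omega^\times$ is empty on $\mathcal E$. The Harris--FKG inequality for
Poisson processes \cite[Theorem 20.4]{LP} gives
$$
P(\omega\in\mathcal E\cap\mathcal H)
\le P(\omega^\times=\emptyset)\,P(\omega^\circ\in\mathcal E)\,P(\omega^\circ\in\mathcal H)
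=P(\omega\in\mathcal E)\,P(\omega^\circ\in\mathcal H).
$$
It remains to prove that $P(\omega^\circ\in\mathcal H)\le C(\rho/u)^\eta$. By
monotonicity we may take $\omega^\circ$ from the soup in the whole plane.

The filled $\CLE$ loops in $\DD$ that meet $\overline{B(0,1/2)}$ lie a.s.\ in
a compact subset of $\DD$. So we can fix $b\in(1/2,1)$ such that, with
probability at least $1/2$, no cluster of the soup in $\DD$ crosses the
annulus $\{1/2\le|w|\le b\}$. We claim that, for $\rho\le t\le bt'$,
\begin{equation}\label{mass}
E\,\#\{\text{loops of $\omega^\circ$ that meet $\overline{B(0,t)}$ and $B(0,t')^c$}\}
\le C(t/t')^\eta .
\end{equation}
To see this, root each loop at its point of largest modulus $R$. By the bubble
decomposition of the loop measure \cite{LW} and scaling, the loops with this
modulus in $dR$ that reach radius $bR$ have mass $C\,dR/R$. After hitting
radius $t$, such a loop is a Brownian motion conditioned to leave $B(0,R)$ at
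the root. By Harnack's inequality, until it reaches radius $R/2$ its law is
comparable with that of an unconditioned Brownian motion. The latter closes a
loop around the origin in each dyadic annulus with conditional probability at
least $c$. So the loop fails to enclose radius $t$ with probability at most
$C(t/R)^\eta$. No loop of $\omega^\circ$ encloses radius $t\ge\rho$, and
integration over $R\ge t'$ gives (\ref{mass}).

Let $L$ be a large constant. Put $R_j=\frac u2e^{-Lj}$ and
$A_j=\{R_j/2\le|w|\le bR_j\}$ for $1\le j\le m$, where $m$ is the largest
index with $R_m\ge4\rho$. We may assume $m\ge1$. On $\mathcal H$, each $A_j$
is crossed by a chain of loops that all meet $A_j$. Call a loop of
$\omega^\circ$ \emph{long} if it meets at least two of the annuli, and
\emph{short} otherwise. Let $N$ be the number of annuli met by long loops. By
(\ref{mass}), the loops that meet exactly $k+1\ge2$ annuli have intensity at
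most $Cme^{-\eta Lk}$. Hence
$$
Ee^N\le\exp\Big(Cm\sum_{k\ge1}e^{k+1}e^{-\eta Lk}\Big)\le e^{m/4}
$$
for $L$ large enough, and $P(N\ge m/2)\le e^{-m/4}$.

Let $O_j$ be the event that the short loops meeting $A_j$ contain no chain
that crosses $A_j$. These events are independent of each other and of the long
loops. By (\ref{mass}), with probability at least $c$ no loop of
$\omega^\circ$ meets both $A_j$ and $B(0,R_j)^c$. Independently, with
probability at least $1/2$ the loops contained in $B(0,R_j)$ do not cross
$A_j$. Thus $P(O_j)\ge c/2$. On $\mathcal H$, the event $O_j$ fails for every
annulus that is met by no long loop. Therefore
$$
P(\omega^\circ\in\mathcal H)\le e^{-m/4}+(1-c/2)^{m/2}\le C(\rho/u)^\eta.\qedhere
$$
\end{proof}

We now apply Theorem \ref{tMain}. Let $r$ be small and $r'\le r$. Take
$a=\alpha$, $\eps=r^{1/4}$, the splitting of Example \ref{eCLE}, and the
densities $m_1,m_2$ of $\mu_r,\mu_{r'}$. Note that
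$r/\rho=\rho/\eps^2=\eps$.

The first bound of Condition 1 follows from Lemma \ref{lOne}. For the second,
put $s=\frac12|z-w|\wedge d(z)\wedge d(w)$. The loops of the soup contained in
$B(z,s)$ and those contained in $B(w,s)$ form independent soups. The event
$E_r(z)$ is decreasing, so it implies the same event for the soup in $B(z,s)$,
and likewise for $w$. Hence $P(E_r(z)\cap E_r(w))\le C(r/s)^{2\alpha}$, and
the same holds for $r'$.

Let $z\in D_\eps\setminus G$. Then $B(z,\rho)$ meets a filled loop that meets
the grid. If $m_i(z)>0$, this disc also contains a point of the carpet, so it
meets the loop itself. Lemma \ref{lBig} with $u=\eps^2$ gives Condition 2 with
$\Delta=C\eps^\eta$.

Let $z\in G$, and let $V$ be the component of $W$ that contains $z$. Then
$\CR(z,V)\ge\rho$, and Lemma \ref{lOne} in $V$ gives
$f_i(z)=c_\kappa\CR(z,V)^{-\alpha}(1+O(\eps^\eta))$ for $i=1,2$. Thus
$|f_1(z)-f_2(z)|\le C\eps^\eta f_1(z)$, and Condition 3 follows on taking
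expectations. We conclude that
\begin{equation}\label{cauchy}
E|\mu_r(\varphi)-\mu_{r'}(\varphi)|\le Cr^\theta,\qquad r'\le r,
\end{equation}
for every bounded $\varphi$ that vanishes outside a set $K$ with
$\int_Kd^{-\beta}dz<\infty$ for some $\beta>\alpha$.

So $\mu_r(\varphi)$ converges in $L_1$ at a power rate. By the
Borel--Cantelli lemma it converges a.s.\ along $r=\lambda^k$, for every
rational $\lambda\in(0,1)$. For $\varphi\ge0$ the quantity
$r^\alpha\mu_r(\varphi)$ increases with $r$. Letting $\lambda\uparrow1$, we
get a.s.\ convergence as $r\to0$. A countable dense family of test functions
now gives statement 1, and Lemma \ref{lOne} gives the mean of $\mu$.

On a small disc around $z$, a conformal map $f$ multiplies all distances by
$|f'(z)|(1+o(1))$. There the $r$-neighbourhood of the image carpet lies
between the images of the neighbourhoods of $\Upsilon$ of radii
$(1\pm o(1))r/|f'(z)|$. Both contents exist a.s., so the covariance rule
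follows.

In particular, $q=P(\mu=0)$ does not depend on $D$, and $q<1$. Split $\DD$
into two half-discs. For each of them $U^*$ is a.s.\ non-empty, since only
finitely many loops are large and none touches $\partial\DD$. The restriction
property gives $q\le q^2$, so $q=0$. Now let $U$ be a rational disc with
$\overline U\subset D$. If $U^*=\emptyset$, then every smaller concentric
closed disc is covered by finitely many disjoint filled loops, hence by one.
In that case $U\cap\Upsilon=\emptyset$. Therefore $U\cap\Upsilon\ne\emptyset$
implies $U^*\ne\emptyset$, and then $\mu(U)>0$ a.s. This proves statement 2.

Under the assumption of statement 3, the $r$-neighbourhood of $\partial D$ has
area $O(r^{\beta'})$ for some $\beta'>\alpha$. Its part outside $D$ is thus
negligible, and (\ref{cauchy}) applies to $\varphi=\one_D$. So $\mu_r(D)$
converges a.s.\ and in $L_1$. The limit is at least $\mu(D)$, and by Lemma
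\ref{lOne} it has the same finite mean. Hence it equals $\mu(D)$.
\end{proof}

\section{The boundary cluster of the critical Ising model}

Let $D$ be a Jordan domain with smooth boundary, and consider the model of
Example \ref{eIsing} in $V_\delta=D\cap\delta\ZZ^2$. \emph{Contours} are the
dual loops that separate $+$ from $-$ spins. At a face with alternating spins
they are drawn so as to separate the two $+$ sites. Besides the FKG inequality
and monotonicity in boundary conditions, we use two known results.

The first is the theorem of Benoist and Hongler \cite{BH}: as $\delta\to0$,
the contours converge in law to the nested $\CLE_3$ in $D$. Here the
macroscopic loops are matched one to one, and matched loops are close in the
uniform distance up to reparametrization. Let $\Upsilon$ be the carpet of the
outermost loops, for which $\alpha=5/96$. The distance from a point to $\Cc$
is, up to $O(\delta)$, its distance to the outermost contour around it. So, in
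a coupling in which the contours converge a.s.,
\begin{equation}\label{distconv}
\dist(z,\Cc)\to\dist(z,\Upsilon),\qquad z\in D\setminus\Upsilon .
\end{equation}

The second is the Russo--Seymour--Welsh estimate \cite{DHN,CDH}. Let
$B_n=\{x\in\ZZ^2:|x|\le n\}$ and $n\ge10$. Whatever the spins outside
$B_{8n}\setminus B_{n/2}$, with probability at least $c$ there are a $+$
circuit around the origin in $B_{2n}\setminus B_{n+1}$ and a $+$ path from
$B_n$ to $B_{4n}^c$. Freezing some spins to $+$ only increases this
probability. Consequently, under any $P_V$, and in $B_N$ under any boundary
conditions,
\begin{equation}\label{rsw}
P(\text{no $+$ circuit around the origin in }B_N\setminus B_{n+1})\le C(n/N)^\eta .
\end{equation}

Put $\pi(n)=P_{B_n}(0\in\Cc)$; this function is non-increasing. Define
$$
\mu^\delta=\frac{\delta^2}{\pi(1/\delta)}\sum_{x\in\Cc\cap V_\delta}\boldsymbol\delta_x ,
$$
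where $\boldsymbol\delta_x$ is the unit mass at $x$.

\begin{thm}\label{tIsing}
Jointly with the contours, $\mu^\delta$ converges in law to $\mu/c_3$ in the
weak topology on $\overline D$, where $\mu$ is the Minkowski content of the
$\CLE_3$ carpet. In particular,
$\delta^2|\Cc\cap V_\delta|/\pi(1/\delta)$ converges in law to $\mu(D)/c_3$.
\end{thm}

\begin{rem}
The normalization does not depend on $D$. The proof of Lemma \ref{lArm}(ii)
also gives $\pi(n)=n^{-5/96+o(1)}$. We do not prove that $n^{5/96}\pi(n)$
converges.
\end{rem}

\begin{proof}
Let $\mathcal A_0=\{0\in\Cc\}$. For $n\ge10$, let $\mathcal A_n$ be the event
that $\Cc$ contains a site in $B_n$ or adjacent to $B_n$. These events are
increasing. If $V\supset B_n$, then $\mathcal A_n$ is determined by the spins
outside $B_n$.

\begin{lem}\label{lArm}
Let $10\le n\le N$.

{\rm(i)} For every $V$, $P_V(\mathcal A_0)\ge c\,\pi(n)P_V(\mathcal A_n)$. If
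$V\supset B_n$, then $P_V(\mathcal A_0)\le\pi(n)P_V(\mathcal A_n)$.

{\rm(ii)} $\pi(n)\le C(N/n)^{1/16}\pi(N)$.

{\rm(iii)} If $V,V'\supset B_N$, then
$$
|P_V(\mathcal A_0|\mathcal A_n)-P_{V'}(\mathcal A_0|\mathcal A_n)|\le C(n/N)^\eta\pi(n).
$$
\end{lem}

\begin{proof}
(i) Let $V\supset B_n$, and condition on the spins outside $B_n$. By
monotonicity, the probability of $\mathcal A_0$ is then at most
$\pi(n)\one_{\mathcal A_n}$. This is the upper bound.

By FKG, with probability at least $cP_V(\mathcal A_n)$ the event
$\mathcal A_n$ occurs together with a $+$ circuit in
$B_{2n}\setminus B_{n+1}$. The outermost such circuit then lies in $\Cc$.
Given this circuit and the spins outside it, the origin is joined to it with
probability at least $\pi(2n)$. Thus
$P_V(\mathcal A_0)\ge c\,\pi(2n)P_V(\mathcal A_n)$. Taking $V=B_{4n}$ gives
$\pi(4n)\ge c\,\pi(2n)$, and the lower bound follows.

(ii) By (i), $\pi(kn)\ge c\,\pi(n)P_{B_{kn}}(\mathcal A_n)$. By
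(\ref{distconv}) in the disc and Lemma \ref{lOne},
$$
\liminf_{n\to\infty}P_{B_{kn}}(\mathcal A_n)\ge ck^{-5/96}.
$$
Since $5/96<1/16$, we can fix $k$ such that $\pi(kn)\ge k^{-1/16}\pi(n)$ for
all large $n$. It remains to iterate this inequality.

(iii) Let $\sigma$ and $\sigma'$ have the laws $P_V(\cdot|\mathcal A_n)$ and
$P_{V'}(\cdot|\mathcal A_n)$. Let $\tau$ be the Ising model in $B_N$ with $-$
boundary conditions. We sample the three configurations site by site from
their conditional laws, using one uniform variable for all three at each site.
By FKG, conditioning on $\mathcal A_n$ can only increase the probability of
$+$ at the next site. With monotonicity, this keeps
$\tau\le\sigma\wedge\sigma'$ on the revealed sites.

At each step we reveal a site of $B_N\setminus B_{n+1}$ that is $*$-adjacent
to $B_N^c$ or to a revealed site with $\tau=-$. We stop when there is no such
site. If $\tau$ has a $+$ circuit around the origin in
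$B_N\setminus B_{n+1}$, then the outermost one, $\Gamma$, has been revealed,
and no site inside it has. Both $\sigma$ and $\sigma'$ equal $+$ on $\Gamma$.
For either of them, $\mathcal A_n$ is the intersection of two events: that
$\Gamma\subset\Cc$, which depends on the spins outside $\Gamma$, and the event
$\mathcal A_n$ for the interior $I$ of $\Gamma$. So the conditional
probability of $\mathcal A_0$ equals $P_I(\mathcal A_0|\mathcal A_n)$ for both
configurations.

If no circuit is found, both conditional probabilities lie in $[0,\pi(n)]$, as
in the proof of (i), since no site of $B_n$ has been revealed. By (\ref{rsw})
this case has probability at most $C(n/N)^\eta$.
\end{proof}

Fix a small $r$, and let $\delta$ be small in terms of $r$. Put $M=1/\delta$
and $n=r/\delta$. Let $\eps$ be $r^{1/4}$ rounded to a multiple of $\delta$.
We work first in an arbitrary $V\subset\delta\ZZ^2$ of bounded diameter with
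connected complement. Denote by $\mathcal A_0(x),\mathcal A_n(x)$ the events
centred at the site $x$, and put
$$
m_1(x)=\frac{\one_{\mathcal A_0(x)}}{\pi(M)},\qquad
m_2(x)=\frac{\one_{\mathcal A_n(x)}}{P_{B_M}(\mathcal A_n)}.
$$
We check the conditions of Theorem \ref{tMain} with $a=1/16$ for the splitting
of Example \ref{eIsing}.

Lemma \ref{lArm}(i) gives $Em_2(x)\le CEm_1(x)$. Monotonicity and Lemma
\ref{lArm}(ii) give $Em_1(x)\le Cd(x)^{-1/16}$. For two sites $x,y$, take
disjoint discs around them that lie in $V$ and have a radius $s$ comparable to
$|x-y|\wedge d(x)\wedge d(y)$. Setting all spins outside the disc of $x$ to
$+$ can only increase $m_i(x)$. The resulting variable is an increasing
function of the spins in the disc. Given the other spins, its mean is at most
its mean under $+$ boundary conditions, which is at most $Cs^{-1/16}$. The
same holds for $y$, so
\begin{equation}\label{twopt}
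Em_i(x)m_i(y)\le Cs^{-1/8}.
\end{equation}
If $s$ is of order $\delta$ or smaller, we use $m_i\le C\delta^{-1/16}$
instead. This proves Condition 1.

Let $x$ be the site of a point of $D_\eps$. Suppose that $m_i(x)>0$ and that a
$+$ circuit surrounds $x$ between the radii $2\rho$ and $\eps^2/2$. Then this
circuit lies in $\Cc$, no hole that meets the grid enters it, and the point
belongs to $G$. The absence of such a circuit is a decreasing event, while
$m_i(x)$ is increasing. Hence FKG and (\ref{rsw}) give Condition 2 with
$\Delta=C\eps^\eta$.

On $G$, the conditional law is $P_W$, and $W$ contains the disc of radius
$\rho$ around $x$. By Lemma \ref{lArm}(iii) and (i),
$$
\frac{f_1(x)}{f_2(x)}
=\frac{P_W(\mathcal A_0(x)|\mathcal A_n(x))}{P_{B_M}(\mathcal A_0|\mathcal A_n)}
=1+O\big((r/\rho)^\eta\big).
$$
This gives Condition 3. Therefore
\begin{equation}\label{lattice}
E_V\Big|\int\varphi\,(m_1-m_2)\,dz\Big|\le Cr^\theta,\qquad \delta\le\delta_0(r),
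\end{equation}
uniformly over $V$ and over $|\varphi|\le1$, as long as the integral of
$d^{-1/2}$ over the support of $\varphi$ stays bounded.

For $V=V_\delta$ this integral is bounded over the whole domain, because
$\partial D$ is smooth. Let $\varphi$ be continuous with $|\varphi|\le1$, and
take the coupling in which (\ref{distconv}) holds. For all but countably many
$r$ we have $P_{B_M}(\mathcal A_n)\to p(r)$, with $p$ as in the proof of Lemma
\ref{lOne}. The carpet and the set $\{z:\dist(z,\Upsilon)=r\}$ have zero area.
So, by bounded convergence,
$$
\int\varphi\,m_2\,dz\to\frac{r^\alpha}{p(r)}\,\mu_r(\varphi)
\quad\text{a.s.\ as }\delta\to0 .
$$
By statements 1 and 3 of Theorem \ref{tCLE}, the right-hand side tends to
$\mu(\varphi)/c_3$ as $r\to0$. Also
$E|\mu^\delta(\varphi)-\int\varphi\,m_1dz|\to0$, by the continuity of
$\varphi$ and Condition 1. Now (\ref{lattice}) shows that
$\mu^\delta(\varphi)\to\mu(\varphi)/c_3$ in probability.
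\end{proof}

\section{The sizes of all clusters}

Since (\ref{lattice}) is uniform in the domain, it applies inside every
contour. We keep the setting of Section 5, and give the outermost contours and
loops depth $1$. A $+$ cluster other than $\Cc$ is bounded from outside by a
contour of even depth. Inside a loop $\ell$ of the nested $\CLE_3$, the next
generation of loops is a $\CLE_3$. Let $\mu_\ell$ be the Minkowski content of
its carpet, as a measure on the interior of $\ell$.

Let $X_1\ge X_2\ge\dots$ be the total masses of $\mu$ and of the measures
$\mu_\ell$, where $\ell$ has even depth. Let
$X_1^\delta\ge X_2^\delta\ge\dots$ be the numbers
$\delta^2|\mathcal K|/\pi(1/\delta)$, followed by zeros, where $\mathcal K$
runs over $\Cc\cap V_\delta$ and the other $+$ clusters.

\begin{thm}\label{tAll}
As $\delta\to0$, the sequence $(X_i^\delta)$ converges in law to $(X_i/c_3)$
in the space of square-summable sequences. In particular, the normalized size
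of the largest $+$ cluster has a limit law.
\end{thm}

\begin{proof}
We use the same coupling, and call $\delta^2/\pi(1/\delta)$ times the number
of sites of a set its mass. Fix a rational point of $D$ and an even $k$. The
contour $\ell^\delta$ of depth $k$ around this point converges to the loop
$\ell$ of depth $k$ around it. Let $\mathcal K$ be the cluster with outer
contour $\ell^\delta$. Let $V$ be the set of sites inside $\ell^\delta$ that
are not corners of faces visited by $\ell^\delta$. The other sites inside
$\ell^\delta$ belong to $\mathcal K$, and the value of $\ell^\delta$ is
determined by the spins outside $V$. Given $\ell^\delta$, the spins in $V$
therefore have law $P_V$, and $\mathcal K\cap V$ is the boundary cluster of
$V$.

Let $\psi:[0,\infty)\to[0,1]$ be continuous and non-decreasing, equal to $0$
on $[0,1]$ and to $1$ on $[2,\infty)$. Apply (\ref{lattice}) conditionally, to
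the function equal to $\psi(\dist(z,\ell^\delta)/u)$ inside $\ell^\delta$ and
to $0$ outside. The analogue of (\ref{distconv}) holds inside $\ell$, by the
convergence of the nested loops. As at the end of Section 5, the mass of
$\mathcal K$ weighted by this function converges in probability to
$$
c_3^{-1}\int\psi(\dist(z,\ell)/u)\,\mu_\ell(dz).
$$

To remove the weight, suppose that $\diam\ell^\delta\ge v$, and let
$x\in\mathcal K$ be within distance $2u$ of $\ell^\delta$. Then $x$ is joined
to distance $v/4$ by a $+$ path. No $+$ circuit surrounds $x$ between the
radii $3u$ and $v/4$, because the $-$ sites along $\ell^\delta$ cross this
annulus. By FKG, (\ref{rsw}) and Lemma \ref{lArm}(ii), the expected mass of
all such sites is at most
$$
C(u/v)^\eta\int_D(v\wedge d(z))^{-1/16}dz .
$$
Without the factor $(u/v)^\eta$, the same expression bounds the expected mass
of all clusters of diameter at least $v$. Letting $u\to0$ and then $v\to0$, we
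find that $\mu_\ell$ is finite and that the mass of $\mathcal K$ converges in
probability to $c_3^{-1}$ times its total mass.

Only finitely many loops have diameter at least $v$, and each of them
surrounds a rational point. Together with Theorem \ref{tIsing}, this gives the
convergence of the masses of all clusters of diameter at least $v$, for every
$v$ that is a.s.\ not the diameter of a loop.

Finally, two sites of one cluster are joined by $+$ paths to the boundaries of
the two discs used in the proof of (\ref{twopt}). So that bound applies, and
for $\delta\le v$ the expected sum of the squared masses of the clusters of
diameter less than $v$ is at most
$$
C\iint_{z,w\in D,\ |z-w|\le3v}\big(|z-w|\wedge d(z)\wedge d(w)\big)^{-1/8}dz\,dw .
$$
This tends to $0$ with $v$. By Fatou's lemma the same bound holds for the
limiting masses. Decreasing rearrangement does not increase distances between
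square-summable sequences, and the theorem follows.
\end{proof}

\end{document}
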